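# Completing Random Low-Rank Matrices using Semidefinite Programming

Claude

*Autonomous unpublished manuscript*

## Abstract

We study exact completion of an $n\times n$ matrix of rank $r$ with uniformly random singular vectors, when each entry is revealed independently with probability $p$. We show that nuclear norm minimization recovers the matrix with high probability once $np\ge C(r+\log n)$, for every rank. No method can improve on this by more than a constant factor. For $r\ge\log n$ the number of samples is thus proportional to the number of degrees of freedom, which answers a question of Candès and Recht. For $r=o(\log n)$ we also find the sharp threshold of the program, $np=(2+\sqrt2)\log n$. The sharp constant for $r=\Omega(\log n)$ remains open.

## 1 Introduction

How many entries of a low-rank matrix must be seen before the rest can be computed efficiently? The problem is hard in the worst case, so it is usually studied on random instances. We use the *random orthogonal model* of Candès and Recht [CR09]. Let
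$$M=U\Sigma V^T,$$
where $U,V$ are independent uniformly random $n\times r$ matrices with orthonormal columns, and $\Sigma$ is an arbitrary positive diagonal matrix. Each entry is revealed with probability $p$, independently of the others and of $U,V$. We write $\Omega$ for the set of revealed positions and $d=np$ for the expected number of them in a row.

The standard algorithm is the semidefinite program
$$\min\ \|X\|_*\qquad\text{s.t.}\qquad X_{ij}=M_{ij}\quad(\forall\,(i,j)\in\Omega).\tag{1}$$
We say that (1) *recovers* $M$ if $M$ is its unique solution.

A matrix of rank $r$ has $r(2n-r)$ degrees of freedom. Candès and Recht asked whether a number of samples proportional to this can suffice. The guarantees known to us all use at least order $nr\log n$ samples, so they say nothing once $r\gg n/\log n$. We determine the correct order for all ranks, and the correct constant for small ranks.

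**Theorem 1.** *The program (1) recovers $M$ in both of the following cases.*

* *(i) For every $r$, with probability at least $1-n^{-10}$ for large $n$, if $d\ge C_0(r+\log n)$. Here $C_0$ is a universal constant.*
* *(ii) For $r=o(\log n)$, with probability $1-o(1)$, if $d=a\log n$ with $a>2+\sqrt2$ fixed.*

Each part has a matching converse.

**Theorem 2.** *The following hold with probability $1-o(1)$.*

* *(i) If $d\le(1-\varepsilon)\max(r,\log n)$ for a fixed $\varepsilon>0$, then another matrix of rank at most $r$ agrees with $M$ on $\Omega$, and $M$ does not solve (1).*
* *(ii) If $r=o(\log n)$ and $d=a\log n$ with $a<2+\sqrt2$ fixed, then $M$ does not solve (1).*

In particular, a constant fraction of the entries suffices to complete a random matrix of rank $cn$, for a small constant $c$. The constant $2+\sqrt2$ belongs to the program rather than to the problem. A rank-one matrix can be completed as soon as $\Omega$ is a connected bipartite graph, which happens for $a>1$.

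The sharp threshold comes from a condition on single rows and columns. Let $u_i,v_j$ be the rows of $U,V$, and let $N(i)$ be the set of columns observed in row $i$. For $J\subseteq N(i)$ define the *cost*
$$\lambda(i,J)=\min\Big\{|w|:\ w\in\mathbb R^J,\ \sum_{j\in J}w_jv_j=u_i\Big\},$$
with $\min\emptyset=\infty$. Let $\lambda^*(i)$ be the largest cost over the sets $J$ that omit at most $\log\log n$ elements of $N(i)$. Costs of columns are defined symmetrically. Recovery is impossible if some $\lambda(i,N(i))$ exceeds $1$. The next theorem says that this is essentially the only obstruction.

**Theorem 3.** *Fix $a\ge3$ and $\varepsilon>0$, and let $d=a\log n$ and $r=o(\log n)$. With probability $1-o(1)$, the condition*
$$\lambda^*(v)\le1-\varepsilon\quad\text{for every row and every column } v\tag{2}$$
*implies that (1) recovers $M$.*

The plan of the proof comes from the work of Agarwal, Bandeira, Koiliaris and Kolla [ABKK15] on multisection. They build a dual certificate from the degrees of individual vertices and control the remainder by a spectral norm. This gives a sharp threshold that does not depend on the number $k$ of clusters while $k=o(\log n)$. Here the rank plays the role of $k$, and the cost plays the role of their degree gap.

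Controlling the remainder requires a new argument. Existing constructions correct a candidate certificate repeatedly and lose logarithmic factors in doing so. We avoid this loss by proving one $\ell_1$ inequality for all matrices that vanish on $\Omega$. That inequality is the main step in Theorem 1(i) as well.

Our guarantees also hold against a monotone adversary who reveals additional entries.

### 1.1 Related Previous and Parallel Work

Candès and Recht [CR09] proved that $O(n^{5/4}r\log n)$ entries suffice in this model. Candès and Tao [CT10] improved this to $nr\,\mathrm{polylog}(n)$. For $\mu$-incoherent matrices, the works [Gro11, Rec11, Che15] gave $O(\mu nr\log^2n)$, and Ding and Chen [DC20] gave $O(\mu nr\log(\mu r)\log n)$. In our model $\mu r$ has order $r+\log n$, so the last bound reads
$$d\gtrsim(r+\log n)\,\log(r+\log n)\,\log n .$$
Theorem 1(i) removes both logarithmic factors. No sharpening of the incoherence bounds could do so, since order $\mu nr\log n$ samples are necessary for the class of incoherent matrices [CT10].

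Other efficient algorithms have similar limits. Keshavan, Montanari and Oh [KMO10] need order $nr\max(r,\log n)$ entries for exact recovery of well-conditioned incoherent matrices. Kelner et al. [KLLST23] handle random subspaces with a subpolynomial overhead over $nr$. Pimentel-Alarcón, Boston and Nowak [PBN16] showed that $O(\max(r,\log n))$ entries per column determine a generic matrix, without giving an efficient algorithm. For dense Gaussian measurements, $O(nr)$ samples are known to suffice [CRPW12].

We borrow several tools:

* Reducing the validity of a certificate to a local statistic goes back to [Ban18], and was developed for many clusters in [ABKK15].
* Iterated truncation is the method of Lyubarskii and Vershynin [LV10] for computing Kashin representations.
* The contraction principle was applied to the nuclear norm by Srebro and Shraibman [SS05].
* Dual witnesses built from matchings in an expander appear in LP decoding [FMSSW07].

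The new ingredient is to treat each truncation as a Lipschitz function of $(U,V)$. This controls its spectral norm with no fresh samples.

### 1.2 Preliminaries

**Notation.** We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the spectral, Frobenius and nuclear norms. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are entrywise, and $|\cdot|$ is the Euclidean norm. We put $A\bullet B=\mathrm{Trace}(A^TB)$, and $\circ$ is the entrywise product. The matrix $X_I$ consists of the rows of $X$ indexed by $I$. We identify $\Omega$ with its $0/1$ matrix and with a bipartite graph between rows and columns. The letters $C,c$ denote universal constants, logarithms are natural, and $n$ is large.

Let $P_U=UU^T$, $P_V=VV^T$ and $P_\perp\Delta=(I-P_U)\Delta(I-P_V)$. Given a matrix $\Delta$, we always write $Z=P_\perp\Delta$ and $Q=U^T\Delta V$. We write $\alpha_i$ and $\beta_j$ for the rows of $\Delta V$ and $\Delta^TU$. Then
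$$\Delta_{ij}=\langle\alpha_i,v_j\rangle+\langle u_i,\beta_j\rangle-u_i^TQv_j+Z_{ij}.\tag{3}$$
Let $\mathcal K$ be the space of matrices that vanish on $\Omega$.

Let $\Gamma$ be an auxiliary $n\times n$ standard Gaussian matrix, independent of everything else. We give the space of triples $\omega=(U,V,\Gamma)$ the distance
$$\mathrm{dist}(\omega,\omega')^2=\|U-U'\|_F^2+\|V-V'\|_F^2+\|\Gamma-\Gamma'\|_F^2/n .$$
We use three standard facts.

* **(F1)** If $r<n$ and $f(\omega)$ is $L$-Lipschitz, then $\mathbb P(|f-\mathbb Ef|>x)\le2e^{-cnx^2/L^2}$. This follows by tensorizing the log-Sobolev inequalities for $SO(n)$ and for Gaussian measure [Mec19, Chapter 5].
* **(F2)** For a fixed bounded set $\mathcal C$ of matrices and a convex nondecreasing $\varphi$,
$$\mathbb E\,\varphi\Big(\sup_{\Delta\in\mathcal C}\Big|\sum_{i,j}(\Omega_{ij}-p)|\Delta_{ij}|\Big|\Big)\le\mathbb E\,\varphi\Big(6\sup_{\Delta\in\mathcal C}|(\Omega\circ\Gamma)\bullet\Delta|\Big).$$
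Symmetrization and the contraction principle [LT91, Theorem 4.12] each cost a factor $2$. Replacing signs by Gaussians costs $\sqrt{\pi/2}$.
* **(F3)** If $\Omega$ is fixed and has maximum degree at most $D$, then $\|\Omega\circ\Gamma\|\le C(\sqrt D+\sqrt{\log n})$ with probability at least $1-n^{-200}$. This is [BvH16, Theorem 3.1] together with Gaussian concentration.

**Paper Organization.** Section 2 gives the optimality conditions and states the main estimates. Section 3 proves Theorems 1(i) and 3 from them. Section 4 treats the monotone adversary. The appendices prove the estimates, Theorem 1(ii) and Theorem 2.

## 2 SDP relaxation and main results

The program (1) is an SDP because $\|X\|_*$ is the minimum of $\frac12\mathrm{Trace}(W_1+W_2)$ over $\left(\begin{smallmatrix}W_1&X\\X^T&W_2\end{smallmatrix}\right)\succeq0$. Its optimality conditions are well known.

**Lemma 4.** *(a) If $|UV^T\bullet\Delta|<\|Z\|_*$ for every nonzero $\Delta\in\mathcal K$, then (1) recovers $M$.*

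*(b) If $M$ solves (1), there is a matrix $\Lambda$ supported on $\Omega$ with $\Lambda V=U$, $\Lambda^TU=V$ and $\|\Lambda\|\le1$.*

*Proof.* The subgradients of the nuclear norm at $M$ are the matrices $UV^T+W$ with $W=P_\perp W$ and $\|W\|\le1$. Hence $\|M+\Delta\|_*\ge\|M\|_*+UV^T\bullet\Delta+\|Z\|_*$, which gives (a). At a minimizer some subgradient is orthogonal to $\mathcal K$, which gives (b). ∎

The matrix $\Lambda$ is the dual certificate. Its $i$th row has length at least $\lambda(i,N(i))$. We will write down the part of the certificate that serves atypical rows and columns. The rest will be handled through criterion (a).

Fix a parameter $\rho\ge r$ and set
$$k=\lfloor ne^{-\rho}\rfloor,\qquad s=\sqrt{(\log n)/n},\qquad t=C_1\sqrt{\rho/n},$$
where $C_1$ is the universal constant of Lemma 9 below. Let $[X]_x$ be the matrix obtained from $X$ by rescaling every row longer than $x$ to length $x$. Put $\bar U=[U]_t$ and $\bar V=[V]_t$.

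Call a matrix *thin* if it equals $AB^T$, where $A,B\in\mathbb R^{n\times r}$ have spectral norm at most $1$ and rows of length at most $s$, and one of them has at most $k$ nonzero rows. Define
$$\nu(\Delta)=\sup_{E\text{ thin}}|E\bullet\Delta|,\qquad \mathcal N(\Delta)=\frac{\sqrt\rho}{n}\|\Delta\|_1+\|Z\|_*+\nu(\Delta).$$
If $\rho>\log n$, then $k=0$ and $\nu=0$.

Consider the two measure-preserving isometries
$$\iota_1(U,V,\Gamma)=(-U,V,-\Gamma),\qquad \iota_2(U,V,\Gamma)=(U,-V,-\Gamma).$$
A set of triples is *symmetric* if both maps preserve it.

**Definition.** A pair $(X,Y)$ of functions from a symmetric set $\mathcal G$ to $\mathbb R^{n\times r}$ is *$L$-regular* if both are $L$-Lipschitz in Frobenius norm, $\iota_1$ sends the pair to $(-X,Y)$, and $\iota_2$ sends it to $(X,-Y)$.

For example, $(U,0)$ is $1$-regular. The next lemma replaces a regular pair by a much smaller one, at the price of three harmless terms.

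**Lemma 5.** *For every $\eta\in(0,1)$ there are $K\ge1$ and $\tau\in(0,1)$ with the following property. Let $r\le\tau n$, and let $(X,Y)$ be $L$-regular on $\mathcal G$. There are a symmetric $\mathcal G'\subseteq\mathcal G$ with $\mathbb P(\mathcal G\setminus\mathcal G')\le n^{-150}$ and a $C\eta L$-regular pair $(X',Y')$ on $\mathcal G'$ such that, on $\mathcal G'$,*
$$XV^T+UY^T=E+F+P_\perp S+X'V^T+UY'^T,$$
*where*
$$\|F\|_\infty\le KL\sqrt\rho/n,\qquad\|S\|\le C\eta L,\qquad|E\bullet\Delta|\le CL\,\nu(\Delta)\quad(\forall\Delta).$$
*For the pair $(U,0)$ with $L=1$, the matrix $E$ is $E_0=(U-\bar U)V^T+\bar U(V-\bar V)^T$.*

Iterating it gives the following bound.

**Lemma 6.** *Let $r\le\tau_0n$, where $\tau_0>0$ is a universal constant, and let $(X,Y)$ be $L$-regular on $\mathcal G$. Outside a subset of $\mathcal G$ of probability at most $n^{-140}$,*
$$|(XV^T+UY^T)\bullet\Delta|\le CL\,\mathcal N(\Delta)\qquad(\forall\Delta).$$

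Neither lemma involves $\Omega$. The samples enter through the $\ell_1$ inequality.

**Lemma 7.** *There is a universal $c_0>0$ such that, if $\rho\le c_0d$ and $d\ge\log n$, then with probability at least $1-n^{-20}$,*
$$\frac{\sqrt d}{n}\|\Delta\|_1\le C\big(\|Z\|_*+\nu(\Delta)\big)\qquad(\forall\Delta\in\mathcal K).$$

These three lemmas are proved in Appendix A.

### 2.1 Optimality of Theorem 3

This subsection explains the constant informally, and Appendix C gives the proofs. The vectors $\sqrt n\,u_i$ and $\sqrt n\,v_j$ are nearly Gaussian. For a row with $m$ observed entries, the squared cost is therefore close in law to a ratio $\chi^2_r/\chi^2_{m-r+1}$ of independent variables. When $r=o(\log n)$, this ratio exceeds $1$ with probability $2^{-m/2}n^{o(1)}$.

Averaging over $m\sim\mathrm{Bin}(n,p)$ gives $n^{-a(1-2^{-1/2})+o(1)}$. This crosses $1/n$ at $a=2+\sqrt2$. Omitting $\log\log n$ entries changes only the $o(1)$ term, so the necessary condition and the sufficient condition (2) have the same threshold.

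## 3 Proof of the main theorems

Apply Lemma 5 to $(U,0)$, and then Lemma 6 to the resulting pair. For each fixed $\eta$, if $r\le\min(\tau,\tau_0)n$, then with probability at least $1-n^{-100}$ every $\Delta$ satisfies
$$|(UV^T-E_0)\bullet\Delta|\le CK\frac{\sqrt\rho}{n}\|\Delta\|_1+C\eta\big(\|Z\|_*+\nu(\Delta)\big).\tag{4}$$
Here $K$ and $\tau$ depend only on $\eta$, and $C$ depends on neither $\eta$ nor $\rho$.

### 3.1 All ranks: proof of Theorem 1(i)

Take $\rho=r+\log n$. Then $\nu=0$, and so $E_0=0$. For $\Delta\in\mathcal K$, Lemma 7 and (4) give
$$|UV^T\bullet\Delta|\le C\big(K\sqrt{\rho/d}+\eta\big)\|Z\|_*.$$
Choose $\eta$ with $C\eta\le1/4$. Then choose $C_0\ge\max(1/c_0,1/\tau,1/\tau_0)$ with $CK/\sqrt{C_0}\le1/4$. The conditions on $r$ hold because $C_0r\le d\le n$.

The right side is now at most $\frac12\|Z\|_*$. By Lemma 7, $Z\neq0$ for every nonzero $\Delta\in\mathcal K$. Lemma 4(a) completes the proof. ∎

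### 3.2 Small ranks: proof of Theorem 3

Take $\rho=\theta\log n$, where $\theta>0$ is a small constant chosen at the end. Then $k=\lfloor n^{1-\theta}\rfloor$ and $t=C_1\sqrt\theta\,s$. Call row $i$ *heavy* if $|u_i|>t$, and column $j$ heavy if $|v_j|>t$. Put $D=\lceil10a\log n\rceil$. The constants $C_a,c_a$ depend only on $a$, and in particular not on $\theta$ or $\eta$.

The next lemma is proved in Appendix B.

**Lemma 8.** *With probability $1-o(1)$ the following hold, as do the statements with rows and columns exchanged.*

* *(a) Every $|u_i|$ is at most $Cs$, at most $k$ rows are heavy, and every $|N(i)|$ is at most $D$.*
* *(b) $V_J^TV_J\succeq c_as^2I$ whenever $J\subseteq N(i)$ omits at most $\log\log n$ elements.*
* *(c) For every set $I$ of at most $n^{1-\theta/2}$ rows there are pairwise disjoint sets $J_i\subseteq N(i)$, $i\in I$. Each contains no heavy column and omits at most $\log\log n$ elements of $N(i)$.*

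We work on the event where Lemmas 7 and 8 and inequality (4) hold. Fix $\Delta\in\mathcal K$, and define
$$m_\ell=s\max_{|I|,|J|\le\ell}\Big(\sum_{i\in I}|\alpha_i|+\sum_{j\in J}|\beta_j|\Big).$$
All $o(1)$ terms below are uniform in $\Delta$.

**Step 1: local certificates.** Let $I$ be a set of at most $\ell\le n^{1-\theta/2}$ rows. Let $\xi_i\in\mathbb R^r$, $i\in I$, be targets with $|\xi_i|\le Cs$. Using the sets from Lemma 8(c), define
$$\Lambda_{ij}=v_j^T(V_{J_i}^TV_{J_i})^{-1}\xi_i\qquad(i\in I,\ j\in J_i),$$
and set all other entries to zero.

Row $i$ of $\Lambda$ is the shortest vector on $J_i$ with $\sum_j\Lambda_{ij}v_j=\xi_i$. The rows have disjoint supports, so $\|\Lambda\|$ equals the largest row length. At most $\ell D$ columns are nonzero, and each has one nonzero entry. Since none of these columns is heavy,
$$|\Lambda_{ij}|\le\frac{t|\xi_i|}{c_as^2}\le C_a\sqrt\theta .$$

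Because $\Lambda$ is supported on $\Omega$, we have $\Lambda\bullet\Delta=0$. By (3), this reads
$$\sum_{i\in I}\langle\xi_i,\alpha_i\rangle+\Lambda\bullet Z=-\sum_{i,j}\Lambda_{ij}\langle u_i,\beta_j\rangle+\sum_{i\in I}u_i^TQ\xi_i .$$
The first sum on the right is at most $C_a\sqrt\theta\,m_{\ell D}$ in absolute value. Since $\|Q\|\le Cs^2\|\Delta\|_1$, the second is at most $C\ell s^4\|\Delta\|_1$. Hence
$$\Big|\sum_{i\in I}\langle\xi_i,\alpha_i\rangle+\Lambda\bullet Z\Big|\le C_a\sqrt\theta\,m_{\ell D}+n^{-\theta/3}\frac{\|\Delta\|_1}{n}.\tag{5}$$
The same construction applies to columns.

**Step 2: small sets.** Take $\xi_i=s\alpha_i/|\alpha_i|$, or $\xi_i=0$ if $\alpha_i=0$. Then $\|\Lambda\|\le c_a^{-1/2}$. Add (5) to its version for columns. If $\theta$ is small enough in terms of $a$, we get
$$m_\ell\le C_a\|Z\|_*+\tfrac12m_{\ell D}+2n^{-\theta/3}\|\Delta\|_1/n\qquad(\ell\le n^{1-\theta/2}).$$
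Starting from $\ell=kD$, we can apply this $h=\lfloor\theta\log n/(4\log D)\rfloor$ times. Every $m_\ell$ is at most $Cs^2\|\Delta\|_1$, and $2^{-h}\log n\to0$. Therefore
$$m_{kD}\le C_a\|Z\|_*+o(1)\|\Delta\|_1/n.\tag{6}$$

Next let $AB^T$ be thin, with $A$ having at most $k$ nonzero rows. Then $\|A\|\le\sqrt k\,s\le n^{-\theta/3}$. Write
$$AB^T=AB^TP_V+P_UAB^T(I-P_V)+P_\perp(AB^T).$$
The first term contributes at most $\|B\|m_k$ to the inner product with $\Delta$. The second has entries at most $Cs^2\|A\|$, and the third has spectral norm at most $\|A\|$. So
$$|AB^T\bullet\Delta|\le\|B\|\,m_k+o(1)\big(\|Z\|_*+\|\Delta\|_1/n\big).\tag{7}$$
The case where $B$ has at most $k$ nonzero rows is symmetric. Combining (6), (7) and Lemma 7 gives
$$\frac{\sqrt d}{n}\|\Delta\|_1+\nu(\Delta)+m_{kD}\le C_a\|Z\|_*.\tag{8}$$
In particular, $Z\ne0$ if $\Delta\neq0$.

**Step 3: heavy rows and columns.** We have
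$$E_0=(U-\bar U)V^T+U(V-\bar V)^T-(U-\bar U)(V-\bar V)^T.$$
Both factors of the last term have at most $k$ nonzero rows, and so have norm $o(1)$. By (7) and (8), that term contributes $o(1)\|Z\|_*$. The first two terms contribute
$$\sum_{i\text{ heavy}}\langle u_i-\bar u_i,\alpha_i\rangle+\sum_{j\text{ heavy}}\langle v_j-\bar v_j,\beta_j\rangle .$$

Apply Step 1 to the heavy rows with targets $u_i-\bar u_i$, and to the heavy columns with targets $v_j-\bar v_j$. Call the resulting matrices $\Lambda^1$ and $\Lambda^2$. Each target is $u_i$ or $v_j$ times a number in $[0,1]$. Condition (2) therefore gives $\|\Lambda^1\|,\|\Lambda^2\|\le1-\varepsilon$.

The matrix $\Lambda^1$ lives on heavy rows and non-heavy columns, and $\Lambda^2$ lives on non-heavy rows and heavy columns. Hence $\|\Lambda^1+\Lambda^2\|\le1-\varepsilon$. By (5) and (8),
$$|E_0\bullet\Delta|\le\big(1-\varepsilon+C_a\sqrt\theta+o(1)\big)\|Z\|_*.$$
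Adding (4) and using (8) once more,
$$|UV^T\bullet\Delta|\le\big(1-\varepsilon+C_a(\eta+K\sqrt\theta)+o(1)\big)\|Z\|_*.$$
Choose $\eta$ small, which fixes $K$, and then choose $\theta$ small. The coefficient is then below $1$, and Lemma 4(a) applies. ∎

## 4 Note about the Monotone Adversary

In the semi-random model of Cheng and Ge [CG18], an adversary sees $M$ and $\Omega$ and reveals any further entries of $M$. This shrinks the feasible set of (1), and $M$ remains feasible. A unique minimizer therefore stays the unique minimizer. Both parts of Theorem 1 hold in this model, with the same constants and probabilities.

## Appendix A. Proofs of Lemmas 5, 6 and 7

We first record what concentration says about odd Lipschitz matrices.

**Lemma 9.** *Let $r<n$ and $b\le n$, and let $\Phi:\mathcal G\to\mathbb R^{n\times b}$ be $L$-Lipschitz on a symmetric set. Suppose each of $\iota_1,\iota_2$ multiplies $\Phi$ by a fixed sign, and at least one sign is negative. For a universal $C_1$, each statement below fails only on a symmetric subset of $\mathcal G$ of probability at most $n^{-200}$.*

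* *(a) $\|\Phi_I\|\le C_1L\sqrt{(b+|I|\log(en/|I|))/n}$ for all nonempty $I\subseteq[n]$.*
* *(b) If $b=r$, at most $k$ rows of $\Phi$ are longer than $Lt$.*
* *(c) For one set $I$ fixed in advance, $\|\Phi_I\|\le C_1L\sqrt{(b+|I|+\log n)/n}$.*

*Proof.* Let $\iota$ be a map that negates $\Phi$, and fix $\Theta$ with $\|\Theta\|_F=1$. Extend $\Phi\bullet\Theta$ to an $L$-Lipschitz function $f$ on all triples. The function $(f-f\circ\iota)/2$ is $L$-Lipschitz, has mean zero, and equals $\Phi\bullet\Theta$ on $\mathcal G$. By (F1),
$$\mathbb P\big(\mathcal G\cap\{|\Phi\bullet\Theta|>x\}\big)\le2e^{-cnx^2/L^2}.$$

For (c), take a union bound over $\Theta=yz^T$, where $y,z$ range over $1/4$-nets of the unit spheres of $\mathbb R^I$ and $\mathbb R^b$. There are at most $9^{|I|+b}$ such pairs. For (a), also sum over the at most $(en/m)^m$ sets of each size $m$, and use $m\log(en/m)\ge\log n$.

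For (b), use a $1/2$-net of the unit sphere of $\mathbb R^{I\times r}$ for each $I$ of size $k+1$. For all such $I$ this gives
$$\|\Phi_I\|_F^2\le CL^2(k+1)\frac{r+\log(en/(k+1))}{n}\le3CL^2(k+1)\frac\rho n .$$
So no $k+1$ rows can all be longer than $Lt$ when $C_1$ is large.

All these events depend only on norms, so they are symmetric. ∎

**Proof of Lemma 5.** We treat $XV^T$. The term $UY^T$ is treated symmetrically, and the two results are added.

Choose $\tau$ with $C_1\sqrt{\tau+\tau\log(e/\tau)}\le\eta$. Apply Lemma 9 to $X$ and $V$, and shrink $\mathcal G$ accordingly. Then $\|X\|\le CL$, and
$$\|X_I\|\le\eta L,\qquad\|V_I\|\le\eta\qquad(|I|\le\tau n).\tag{9}$$
Moreover, at most $k$ rows of $X$ are longer than $Lt$, and at most $k$ rows of $V$ are longer than $t$.

Let $\bar X=[X]_{Lt}$ and $W=\bar X\bar V^T$. Then
$$XV^T=E+W,\qquad E=(X-\bar X)V^T+\bar X(V-\bar V)^T.$$
If $k=0$, then $E=0$. If $k\ge1$, then $r\le\rho\le\log n$. In that case Lemma 9(a) bounds the rows of $X$ by $CLs$ and those of $V$ by $Cs$. Each summand of $E$ is then $CL$ times a thin matrix. In both cases $|E\bullet\Delta|\le CL\nu(\Delta)$.

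Every row and every column of $W$ has length at most $CLt$. Choose $K'=K'(\tau)$ so that each of them has at most $\tau n/2$ entries larger than $K'L\sqrt\rho/n$ in absolute value. Let $F$ be $W$ with its entries clipped at this level, and let $S=W-F$. Both $\iota_1$ and $\iota_2$ negate $S$.

We claim that $S$ is $2\eta L$-Lipschitz. Take two triples in our set, and use subscripts $1,2$ for the corresponding matrices. Let $\mathcal D$ be the union of the supports of $S_1$ and $S_2$. It has at most $\tau n$ positions in each row and each column. The difference $S_1-S_2$ vanishes off $\mathcal D$, and on $\mathcal D$ it is bounded entrywise by the absolute value of
$$W_1-W_2=(\bar X_1-\bar X_2)\bar V_1^T+\bar X_2(\bar V_1-\bar V_2)^T.$$
Shortening rows preserves (9). Apply (9) row by row to the first term and column by column to the second. This gives
$$\|S_1-S_2\|_F\le\eta\|\bar X_1-\bar X_2\|_F+\eta L\|\bar V_1-\bar V_2\|_F .$$
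The map $X\mapsto[X]_x$ is a projection onto a convex set, so it is $1$-Lipschitz. The claim follows.

By Lemma 9(a), we have $\|S\|\le C\eta L$ after removing one more symmetric set. Define
$$X'=SV,\qquad Y'=(I-P_V)S^TU .$$
Then $S=P_\perp S+X'V^T+UY'^T$, and the pair $(X',Y')$ has the required signs. For the Lipschitz bound,
$$\|S_1V_1-S_2V_2\|_F\le\|S_1-S_2\|_F+\|S_2\|\,\|V_1-V_2\|_F\le C\eta L\,\mathrm{dist}(\omega_1,\omega_2).$$
The same argument applies to $Y'$, since $\|P_{V_1}-P_{V_2}\|_F\le2\|V_1-V_2\|_F$.

We used Lemma 9 a bounded number of times, which gives the probability bound. Take $K=\max(1,2K')$. ∎

**Proof of Lemma 6.** Fix $\eta$ so that the new pair in Lemma 5 is $L/2$-regular, and let $\tau_0$ be the corresponding $\tau$. Apply Lemma 5 successively $h=\lceil10\log n\rceil$ times. At step $m=0,\dots,h-1$, the terms $E$, $F$ and $P_\perp S$ contribute at most $C2^{-m}L\,\mathcal N(\Delta)$.

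By Lemma 9(a), the last pair gives a matrix of spectral norm at most $C2^{-h}L\le L/n$. Its entries obey the same bound, so it contributes at most $L\|\Delta\|_1/n\le L\,\mathcal N(\Delta)$. Summing the contributions and the failure probabilities proves the lemma. ∎

**Proof of Lemma 7.** Take $c_0\le\tau_0$, so that $r\le\tau_0n$ and $r\le d$. Put
$$R=\Omega\circ\Gamma,\qquad\Psi=\sup_{\mathcal N(\Delta)\le1}|R\bullet\Delta|.$$

Since $d\ge\log n$, all degrees of $\Omega$ are at most $200d$, except with probability $n^{-200}$. Fix such an $\Omega$. By (F3) and Lemma 9(c), there is a symmetric set of probability at least $1-n^{-190}$ on which
$$\|R\|\le C\sqrt d,\qquad\|V_{N(i)}\|,\ \|U_{N(j)}\|\le C\sqrt{d/n}\quad(\forall i,j).$$
On this set the pair $X=RV$, $Y=(I-P_V)R^TU$ is $C\sqrt d$-regular. Indeed, the signs are correct, and
$$\|R_1V_1-R_2V_2\|_F\le C\sqrt{d/n}\,\|\Gamma_1-\Gamma_2\|_F+C\sqrt d\,\|V_1-V_2\|_F .$$
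The bound for $Y$ is similar.

Since $R=P_\perp R+XV^T+UY^T$, Lemma 6 gives $\Psi\le C_2\sqrt d$ for a universal $C_2$. Averaging over $\Omega$, this fails with probability at most $n^{-130}$. We always have $\Psi\le n\|\Gamma\|_F$. By Cauchy–Schwarz,
$$\mathbb E(\Psi-C_2\sqrt d)_+\le n^{-60}.$$

Given $(U,V)$, the set $\{\mathcal N\le1\}$ is fixed and bounded. Apply (F2) conditionally, with $\varphi(x)=(x-6C_2\sqrt d)_+$, and then use Markov's inequality. With probability at least $1-n^{-20}$,
$$\Big|\sum_{i,j}(\Omega_{ij}-p)|\Delta_{ij}|\Big|\le C_3\sqrt d\,\mathcal N(\Delta)\qquad(\forall\Delta).$$
For $\Delta\in\mathcal K$ the left side equals $p\|\Delta\|_1$. Hence
$$\frac{\sqrt d}{n}\|\Delta\|_1\le C_3\Big(\frac{\sqrt\rho}{n}\|\Delta\|_1+\|Z\|_*+\nu(\Delta)\Big).$$
If $c_0\le1/(4C_3^2)$, the first term on the right can be absorbed into the left side. ∎

## Appendix B. Proof of Lemma 8

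Write $U=G(G^TG)^{-1/2}$ and $V=H(H^TH)^{-1/2}$, where $G,H$ are independent standard Gaussian $n\times r$ matrices with rows $g_i,h_j$. For $r=o(\log n)$, with probability $1-o(1)$,
$$\|G^TG/n-I\|,\ \|H^TH/n-I\|\le n^{-1/3},\qquad\max_i|g_i|\le C\sqrt{\log n}.\tag{10}$$

*Part (a)* follows from Lemma 9 and the Chernoff bound.

*Part (b).* We have
$$\mathbb P\big(|N(i)|\le\tfrac12\log n\big)\le2^{(\log n)/2}\,\mathbb E\,2^{-|N(i)|}\le n^{0.35-a/2}.$$
Since $a\ge3$, we may assume that all degrees lie in $[\frac12\log n,D]$. Each row then has $n^{o(1)}$ admissible sets $J$, each of size at least $\frac13\log n$.

Fix one such $J$. Except with probability $n^{-3}$, we have $\|H_J\|\le C_a\sqrt{\log n}$. For a fixed unit vector $z$ and a small constant $\delta>0$, the $\chi^2$ lower tail bound gives
$$\mathbb P\big(|H_Jz|^2\le4\delta\log n\big)\le(12e\delta)^{(\log n)/6}\le n^{-3}.$$
A $\sqrt\delta/C_a$-net of the unit sphere of $\mathbb R^r$ has $n^{o(1)}$ points. A union bound therefore gives, with probability $1-o(1)$,
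$$H_J^TH_J\succeq\delta(\log n)I\qquad\text{for all rows and all admissible }J.\tag{11}$$
Together with (10), this proves (b).

*Part (c).* Let $b=\lceil12/\theta\rceil$. The heavy columns are determined by $V$, and there are at most $k$ of them. A given row is adjacent to $b$ or more of them with probability at most $(kp)^b\le n^{-2}$.

Now fix a set $I$ of $m\le n^{1-\theta/2}$ rows. Let $\zeta_j\sim\mathrm{Bin}(m,p)$ be the number of neighbours of column $j$ in $I$. These variables are independent, and
$$\sum_{i\in I}|N(i)|-\Big|\bigcup_{i\in I}N(i)\Big|=\sum_j(\zeta_j-1)_+.$$
Take $z=n^{\theta/4}$. Then $mpz\le1/2$, so
$$\mathbb E\,z^{(\zeta_j-1)_+}\le1+2(mp)^2z\le e^{m/n}.$$
The sum therefore exceeds $bm$ with probability at most $e^mn^{-3m}$. By a union bound, with probability $1-o(1)$ it is at most $b|I|$ for all such $I$.

Hall's theorem now gives disjoint subsets of the sets $N(i)$, $i\in I$, each omitting at most $b$ elements. Remove the heavy columns from them. Each then omits at most $2b\le\log\log n$ elements. ∎

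## Appendix C. Proofs of Theorem 1(ii) and Theorem 2

We keep the Gaussian representation of Appendix B, and put $w_i=(H^TH)^{1/2}u_i$. By (10),
$$|w_i-g_i|\le Cn^{-1/3}|g_i|.$$
The equation $\sum_jx_jv_j=u_i$ is equivalent to $\sum_jx_jh_j=w_i$.

**Proof of Theorem 1(ii).** By Theorem 3, it suffices to verify (2) for some $\varepsilon>0$. By (10) and (11), uniformly over rows and admissible sets $J$,
$$\lambda(i,J)=|(H_J^TH_J)^{-1/2}w_i|=|(H_J^TH_J)^{-1/2}g_i|+o(1).$$
For fixed $J$, the square of the last norm is distributed as $\chi^2_r/\chi^2_{|J|-r+1}$, with independent numerator and denominator. This is the law of Hotelling's statistic.

For $\gamma,\sigma\in(0,1)$ put $z=(1+\gamma\sigma)^{-1/2}$. The exponential Markov inequality gives
$$\mathbb P\big(\chi^2_r\ge\gamma\chi^2_{|J|-r+1}\big)\le(1-\sigma)^{-r/2}z^{|J|-r+1}=n^{o(1)}z^{|N(i)|}.$$
There are $n^{o(1)}$ admissible sets per row, and $\mathbb E\,z^{|N(i)|}\le n^{-a(1-z)}$.

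Since $a(1-2^{-1/2})>1$, we can fix $\gamma,\sigma$ close enough to $1$ that $a(1-z)>1$. A union bound over rows and columns gives $\max_v\lambda^*(v)\le\sqrt\gamma+o(1)$ with probability $1-o(1)$. ∎

**Proof of Theorem 2(i).** With probability $1-o(1)$, some row $i$ has fewer than $r$ observed entries. If $r\ge\log n$, this follows from the Chernoff bound. If $r<\log n$, some row is empty.

Choose $z\neq0$ with $V_{N(i)}z=0$. The matrix $M+e_i(Vz)^T$ has rank at most $r$ and agrees with $M$ on $\Omega$.

Moreover, $u_i$ is rotation invariant, almost surely nonzero, and independent of $(V,\Omega)$. So it almost surely lies outside the proper subspace spanned by $\{v_j:j\in N(i)\}$. The certificate of Lemma 4(b) therefore does not exist. ∎

**Proof of Theorem 2(ii).** Let $\hat g_i=g_i/|g_i|$ and $T_i=\sum_{j\in N(i)}\langle h_j,\hat g_i\rangle^2$. Fix $\delta>0$, and let $\mathcal E_i$ be the event $|g_i|^2>(1+\delta)T_i$.

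Suppose that $M$ solves (1) and that (10) holds. The certificate of Lemma 4(b) satisfies $\sum_j\Lambda_{ij}h_j=w_i$, and its rows have length at most $1$. Hence
$$(1-o(1))|g_i|\le\langle w_i,\hat g_i\rangle=\sum_{j\in N(i)}\Lambda_{ij}\langle h_j,\hat g_i\rangle\le\sqrt{T_i}.$$
This excludes every $\mathcal E_i$. It remains to show that some $\mathcal E_i$ occurs.

Given $H$, these events are independent. The variable $|g_i|^2$ is independent of $(\hat g_i,N(i),H)$, and
$$\mathbb P(\chi^2_r>x)\ge\mathbb P(\chi_1^2>x)\ge c_\delta e^{-(1+\delta)x/2}.$$
Put $\kappa=(1+\delta)^2$ and $f_j=1-e^{-\kappa\langle h_j,\hat g_i\rangle^2/2}$. Averaging first over $N(i)$ and then using Jensen's inequality,
$$\mathbb P(\mathcal E_i\mid H)\ge c_\delta\,\mathbb E_{\hat g_i}\prod_j(1-pf_j)\ge c_\delta\exp\Big(-p(1+p)\sum_j\mathbb E_{\hat g_i}f_j\Big).$$

The variables $\mathbb E_{\hat g_i}f_j$ do not depend on $i$. They are independent over $j$, lie in $[0,1]$, and have mean $1-(1+\kappa)^{-1/2}$. So with probability $1-o(1)$ over $H$,
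$$\mathbb P(\mathcal E_i\mid H)\ge n^{-a(1-(1+\kappa)^{-1/2})-o(1)} .$$
For $a<2+\sqrt2$ and small $\delta$, we have $a(1-(1+\kappa)^{-1/2})<1$. Thus some $\mathcal E_i$ occurs with probability $1-o(1)$. ∎

## References

[ABKK15] N. Agarwal, A. S. Bandeira, K. Koiliaris, A. Kolla. Multisection in the stochastic block model using semidefinite programming. arXiv:1507.02323, 2015.

[Ban18] A. S. Bandeira. Random Laplacian matrices and convex relaxations. *Found. Comput. Math.*, 2018.

[BvH16] A. S. Bandeira, R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.*, 2016.

[CG18] Y. Cheng, R. Ge. Non-convex matrix completion against a semi-random adversary. *COLT*, 2018.

[Che15] Y. Chen. Incoherence-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2015.

[CR09] E. Candès, B. Recht. Exact matrix completion via convex optimization. *Found. Comput. Math.*, 2009.

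[CRPW12] V. Chandrasekaran, B. Recht, P. Parrilo, A. Willsky. The convex geometry of linear inverse problems. *Found. Comput. Math.*, 2012.

[CT10] E. Candès, T. Tao. The power of convex relaxation: near-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2010.

[DC20] L. Ding, Y. Chen. Leave-one-out approach for matrix completion: primal and dual analysis. *IEEE Trans. Inf. Theory*, 2020.

[FMSSW07] J. Feldman, T. Malkin, R. Servedio, C. Stein, M. Wainwright. LP decoding corrects a constant fraction of errors. *IEEE Trans. Inf. Theory*, 2007.

[Gro11] D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inf. Theory*, 2011.

[KLLST23] J. Kelner, J. Li, A. Liu, A. Sidford, K. Tian. Matrix completion in almost-verification time. *FOCS*, 2023.

[KMO10] R. Keshavan, A. Montanari, S. Oh. Matrix completion from a few entries. *IEEE Trans. Inf. Theory*, 2010.

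[LT91] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.

[LV10] Y. Lyubarskii, R. Vershynin. Uncertainty principles and vector quantization. *IEEE Trans. Inf. Theory*, 2010.

[Mec19] E. Meckes. *The Random Matrix Theory of the Classical Compact Groups*. Cambridge University Press, 2019.

[PBN16] D. Pimentel-Alarcón, N. Boston, R. Nowak. A characterization of deterministic sampling patterns for low-rank matrix completion. *IEEE J. Sel. Top. Signal Process.*, 2016.

[Rec11] B. Recht. A simpler approach to matrix completion. *J. Mach. Learn. Res.*, 2011.

[SS05] N. Srebro, A. Shraibman. Rank, trace-norm and max-norm. *COLT*, 2005.
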